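\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cP}{\mathcal P}\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}\newcommand{\E}{\mathbb E}
\newcommand{\hV}{\widehat V}\newcommand{\pl}{\mathrm{pl}}

\begin{document}
\title[Invariant Gibbs measures for the 3D Hartree NLS]{Invariant Gibbs measures and global strong solutions for the three-dimensional Hartree NLS in the full subcritical range}
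\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Hartree Schr\"odinger equation on $\mathbb T^3$ with potential $\jb{\nabla}^{-\beta}$. For every $\beta>0$, its Galerkin approximations converge almost surely, for all times, to a flow that preserves the Gibbs measure. This is the whole probabilistically subcritical range. It includes $0<\beta\le1/2$, the regime of singular Gibbs measures. The proof compares consecutive truncations by means of the linearized equation.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the renormalized version of
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=(V*|u|^2)u,\qquad \hV(\xi)=\jb{\xi}^{-\beta},
\end{equation}
on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. Deng, Nahmod and Yue \cite{DNY1} settled the invariance of the Gibbs measure for all defocusing odd powers in dimension two, and singled out the three-dimensional cubic equation as the remaining Gibbs measure problem. That equation is the case $\beta=0$ of \eqref{nls}, and it is critical in their probabilistic scaling. The equations with $\beta>0$ are subcritical and approach it as $\beta\to0$.

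In \cite{DNY3} the same authors proved invariance for $\beta$ close to $1$. They left $\beta>1/2$ to future work, and asked whether the singular range of small $\beta$ can be reached for Schr\"odinger equations \cite[\S1.2.1]{DNY3}. We answer both questions by treating all $\beta>0$.

\subsection{Setup and the main theorem}
Let $\Pi_N$ be the projection to the frequencies $\jb{k}\le N$, with range $\cV_N$. The cutoff $N$ is always dyadic, and the torus has total measure one. Put
\[
\sigma_N=\sum_{\jb{j}\le N}\jb{j}^{-2},\qquad (\mathcal C_Nu)_k=\sum_{\jb{j}\le N}\hV(k-j)\jb{j}^{-2}\,u_k .
\]
The Wick ordered truncation of \eqref{nls}, as in \cite{DNY3}, is
\begin{equation}\label{trunc}
(i\partial_t+\Delta)u_N=\Pi_N\big[(V*|u_N|^2)u_N\big]-\sigma_Nu_N-\mathcal C_Nu_N,\qquad u_N(0)=\Pi_Nu_{\rm in}.
\end{equation}
Its flow preserves the probability measure $\mathrm d\mu_N\propto e^{-H_N(u)}\mathrm du$ on $\cV_N$, where
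\[
H_N(u)=\|u\|_{H^1}^2+\frac12\big\||u|^2-\sigma_N\big\|_{H^{-\beta/2}}^2-\int\mathcal C_Nu\cdot\overline u .
\]

\begin{thm}\label{main}
Let $\beta>0$.
\begin{enumerate}
\item There are $c>0$ and a probability measure $\mu$ on $H^{-1/2-}(\mathbb T^3)$ such that $\|(\Pi_N)_*\mu-\mu_N\|_{\rm TV}\lesssim N^{-c}$.
\item For $\mu$-almost every $u_{\rm in}$, the solutions of \eqref{trunc} converge in $C([-T,T];H^{-1/2-\varepsilon})$, for all $T,\varepsilon>0$, to a limit $u(t)=\Phi_tu_{\rm in}$.
\item Each $\Phi_t$ preserves $\mu$, and for all $t,t'\in\mathbb R$ we have $\Phi_{t+t'}=\Phi_{t'}\Phi_t$ almost everywhere.
\end{enumerate}
\end{thm}

\begin{rem}
By (2), the right hand side of \eqref{trunc} converges as a space-time distribution to $(i\partial_t+\Delta)u$. In this sense $u$ solves the renormalized equation. The solution is strong: it is a function of its initial datum, and it is the limit of the full dyadic sequence.
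\end{rem}

\begin{rem}
We do not solve the critical case $\beta=0$. Our estimates for nonresonant interactions hold there with a loss $N^\varepsilon$, and it is the decay of $\hV$ that absorbs this loss.
\end{rem}

\subsection{A review of previous results}
The subject starts with Bourgain's invariance theorems in dimensions one and two \cite{B94,B96}. For \eqref{nls} he obtained $\beta>2$ in \cite{B97}. The random averaging operators of \cite{DNY1} led to the range of \cite{DNY3}, which is to our knowledge the best previous result. The theory of random tensors \cite{DNY2} gives local well-posedness throughout the subcritical range for power nonlinearities with Gaussian data. More recent results concern fractional dispersion on $\mathbb T^2$ \cite{WYZZ} and white noise on the circle \cite{WN}.

For real-valued fields, Bringmann \cite{Br1} and Oh--Okamoto--Tolomeo \cite{OOT} constructed the Hartree Gibbs measure for all $\beta>0$, building on Barashkov--Gubinelli \cite{BG}. It is singular with respect to the Gaussian free field when $\beta\le1/2$. We prove what we need about the complex-valued measure directly. Singular Gibbs measures are known to be invariant for the Hartree wave equation \cite{Br2} and for the cubic wave equation \cite{BDNY}. There the Duhamel operator gains a derivative, which it does not in \eqref{nls}.

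\subsection{Difficulties and the strategy}

\subsubsection{Expansions of high order}
As $\beta\to0$ one needs Picard iterates of unbounded order. We estimate all of them by a single induction, with no case analysis of pairings. The induction carries one quantity, the operator norm of the derivative of an iterate with respect to the Gaussian data. Conservation of momentum forces an output at frequency $K$ to contain a Gaussian input of frequency $\gtrsim K$. Pisier's inequality \cite{Pi} then allows us to replace the iterate by a free field.

Using derivatives with respect to the noise in place of diagrams is an idea from parabolic theory \cite{LOTT}. The matrix estimate that we end with is a case of the iterated noncommutative Khintchine inequality \cite{HP,DNY2,BLNH,Ka}.

\subsubsection{The measure}
As in \cite{BG,Br1,OOT}, we remove a cubic term from the Gaussian field. An entropy argument in the style of Marton and Talagrand \cite{Ma,Ta} then transfers Gaussian estimates to the Gibbs measure. We need no density with respect to a reference measure.

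\subsubsection{Two feedback loops}
We interpolate between the cutoffs $N$ and $2N$, and show that the derivative of the solution along the interpolation is small at low frequencies. Two parts of the linearized operator are not small.

The first is the response of the low modes of the density $|u|^2$ to perturbations at high frequency. As observed in \cite{B97,DNY3}, it is critical for every $\beta$, and unitarity provides a cancellation. A commutator form of this cancellation is also used in \cite{NZZ}, for regular potentials. Our version is Lemma \ref{density}.

The second comes from the resonant term $u_k\sum_j\hV(k-j)|u_j|^2$. Its linearization has norm about $N^{1-\beta}$, so for small $\beta$ no naive iteration can absorb it. We show in Lemma \ref{shear} that feeding its output back into its input costs only $N^\varepsilon$. The reason is that the loop is a Poisson bracket with a generator of phase rotations, and such rotations preserve the free field.

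What remains is a non-perturbative system at low frequencies. We never estimate it directly. Its stability is inherited from a much smaller cutoff, whose solution has nearly the same low modes.

\subsection{Notations and choice of parameters}
We use the real inner product $(a,a')=\operatorname{Re}\sum_ka_k\overline{a'_k}$, and $\|\cdot\|$ is the $L^2$ norm or the operator norm. For real $F$ put $\nabla F=\partial F/\partial\overline u$ and $\{F,G\}=2(\nabla F,-i\nabla G)$. Let $\Pi_K^\perp=1-\Pi_K$ and $\Delta_K=\Pi_K-\Pi_{K/2}$. An operator has \emph{bandwidth} $B\ge1$ if its Fourier matrix vanishes for $|k-k'|>B$. Let $b=\min(\beta,1/4)$. The constants $c>0$ and $C$, when they appear as exponents, depend only on $\beta$ unless stated otherwise.

We write $X\prec Y$ if $X\le N^\varepsilon Y$ for every $\varepsilon>0$ and all large $N$. For random $X$ this is required outside an event of probability $O(N^{-D})$, for every $D$. Such a bound holds simultaneously for $N^{O(1)}$ values of a parameter. It also holds simultaneously for bounded continuous parameters on which $X$ depends with Lipschitz constant $N^{O(1)}$. A term is \emph{negligible} if it can be made $O(N^{-D})$ for any $D$.

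In Section \ref{global} we fix $c_0\ll1$ and then $\kappa\ll c_0$, both depending on $\beta$. The exponents $\varepsilon$ hidden in $\prec$ are chosen last.

Section \ref{setup} sets up the equations and norms. Section \ref{structure} states the probabilistic estimates and derives the structure of the solution, and Section \ref{prob} proves those estimates. Section \ref{lin} treats the linearized equation. Section \ref{global} completes the proof.

\section{Equations, measures and norms}\label{setup}

\subsection{Interpolation and a gauge transform}
Fix $N$ and $s\in[0,1]$. We work on $\cV_{2N}$, with the multiplier $S=\Pi_N+s\Delta_{2N}$. Decompose $\hV$ smoothly, away from $\xi=0$, into pieces $\hV_L$ supported in $L/2\le|\xi|\le2L$, with $L\geq 1$ dyadic. Only $L\lesssim N$ matters, and $\|V_L\|_{L^1}\lesssim L^{-b}$.

Let $e$ run over the functions $\sqrt2\cos(\xi\cdot x)$, $\sqrt2\sin(\xi\cdot x)$ of the real Fourier basis with $\xi\ne0$, and write $\hV_L(e)=\hV_L(\xi)$. Define
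\[
E_e=SeS,\qquad \rho_e=(E_eu,u),\qquad (C_L)_k=S_k^2\sum_j\hV_L(k-j)S_j^2\jb{j}^{-2},\qquad (C_0)_k=S_k^4\jb{k}^{-2},
\]
\[
\cW_L=\frac12\sum_e\hV_L(e)\rho_e^2-(C_Lu,u),\qquad \cW=\sum_{L\ge1}\cW_L-(C_0u,u).
\]
Note that $|(C_L)_k|\lesssim L^3\jb{k}^{-2}$. Outside Section \ref{prob} we count $C_0$ as a part of $C_1$. With $\cM=\|u\|^2-\sigma_{2N}$, let
\[
H^s=\|u\|_{H^1}^2+\cW+\tfrac12\cM^2,\qquad \mathrm d\mu^s\propto e^{-H^s}\mathrm du .
\]
Then $\mu^1=\mu_{2N}$. The flow of $H^s-\|u\|^2$ preserves $\mu^s$ and $\cM$. The profile $v=e^{it\cM}e^{-it\Delta}u$ solves
\begin{equation}\label{profile}
\dot v=-i\nabla\cW(t,v),\qquad \cW(t,v)=\cW(e^{it\Delta}v).
\end{equation}
We call $v$ a \emph{trajectory} with cutoff $N$. Along a trajectory, operators are conjugated by the linear flow: $E$ stands for $e^{-it\Delta}Ee^{it\Delta}$.

Let $v_N$ denote the profile of \eqref{trunc}, with the phase $\|u_N\|^2-\sigma_N$. Then $v=v_{2N}$ when $s=1$, and $\Pi_Nv=v_N$ when $s=0$.

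Separating the resonant terms gives $\cW_L=Q_L+D_L+\mathrm{const}$. Here, with $w=Su$ and $a_k=S_k^2(|u_k|^2-\jb{k}^{-2})$,
\[
Q_L=\frac12\sum_{\substack{k_1-k_2+k_3=k_4\\k_2\ne k_3}}\hV_L(k_1-k_2)w_{k_1}\overline{w_{k_2}}w_{k_3}\overline{w_{k_4}},
\]
\[
D_L=\frac12\sum_{k,j}\hV_L(k-j)a_ka_j=\frac12\int V_L(x)|r(x)|^2\,\mathrm dx,\qquad r(x)=\sum_ka_ke^{ik\cdot x}.
\]
So $\nabla D_L=f_Lu$, where $f_L$ is the real multiplier $S_k^2\int V_L(x)e^{-ik\cdot x}r(x)\,\mathrm dx$.

Up to a constant, $\sum_L\cW_L$ is a Wick ordered quartic polynomial in $Su$. Write its gradient as $S\cN$, where $\cN$ is a Wick ordered cubic polynomial in $Su$. We will move from one measure $\mu^s$ to the next along the vector field
\[
\cY=-\jb{\nabla}^{-2}\Delta_{2N}\cN .
\]
The error in doing so is $\mathfrak r=\partial_sH^s+\mathrm dH^s\cdot\cY-\operatorname{div}\cY$.

\subsection{The linearized equation}
Given a trajectory and a self-adjoint operator $E$, define
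\[
B_Ey=2(Ev,y),\qquad B_E^\dagger f=-if(t)Ev .
\]
The linearization of \eqref{profile} is $\dot y=\cL y$, where
\[
\cL=\sum_L\big[-i(\varphi_L-C_L)+\cF_L\big],\qquad \varphi_L=\sum_e\hV_L(e)\rho_eE_e,\qquad \cF_L=\sum_e\hV_L(e)B_{E_e}^\dagger B_{E_e}.
\]
The contribution of $D_L$ to $\cL$ is $-if_L$ plus the operator
\[
(y_k)\mapsto\Big(-2iS_k^2v_k\sum_j\hV_L(k-j)S_j^2\operatorname{Re}(\overline{v_j}y_j)\Big).
\]
Write this operator as $Z_L+Z_L'$, where $Z_L$ is the part with $\jb{k},\jb{j}\le L^4$. Let $\cL_{0,L}$ be the $L$-th term of $\cL$ minus $Z_L$, and $\cL_0=\sum_L\cL_{0,L}$.

The removed part factorizes. Let $\Theta$ run over the multipliers $S^2\Pi_{L^4}\cos(k\cdot x)$ and $S^2\Pi_{L^4}\sin(k\cdot x)$, indexed by $L$ and $x$, and give each family the signed measure $\mathrm dm=V_L(x)\,\mathrm dx$. Then
\begin{equation}\label{factor}
\cL=\cL_0+\mathsf C\mathsf B,\qquad (\mathsf By)(t,\Theta)=B_\Theta y,\qquad \mathsf Cf=\int B_\Theta^\dagger f(t,\Theta)\,\mathrm dm .
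\end{equation}
The indices with $L>\ell$ have $|m|$-measure $O(\ell^{-b})$. The operator $i\cL_0$ is symmetric, so
\begin{equation}\label{sympl}
\tfrac{\mathrm d}{\mathrm dt}(iy',y)=\big(i(\dot y'-\cL_0y'),y\big)+\big(iy',\dot y-\cL_0y\big).
\end{equation}

\subsection{Function spaces and linear estimates}
Let $X$ be a normed space, complexified if necessary, and work on an interval $[0,T]$ with $T\le1$. Define
\[
\|a\|_{\cA X}=\inf\Big\{\sum_{n\in\mathbb Z}\big(\sup\|a_n\|+\operatorname{Var}a_n\big):a=\sum_ne^{int}a_n(t)\Big\},
\]
\[
\|g\|_{\cS X}=\sup_{n\in\mathbb Z}\Big\|\int_0^te^{in\tau}g(\tau)\,\mathrm d\tau\Big\|_{\cA X}.
\]
Solutions will be measured in $\cA$ and sources in $\cS$. We omit $X$ when it is $L^2$ or the space of operators on $L^2$.

\begin{lem}\label{spaces}
A bounded bilinear map induces bounded maps $\cA\times\cA\to\cA$ and $\cA\times\cS\to\cS$. We have $\|g\|_{\cS}\lesssim\|g\|_{L^1_t}$, and
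\[
\Big\|\sum_{|\Omega|\le N^{O(1)}}e^{i\Omega t}g_\Omega\Big\|_{\cS}\prec\max_\Omega\|g_\Omega\|.
\]
If the norm of $X$ is within a factor $N^{O(1)}$ of a Hilbert norm, then $\|g\|_{\cS}\prec\sup_n\|\widehat g(n)\|+N^{-D}\|g\|_{L^2_t}$ for any $D$. Here $\widehat g(n)$ are the Fourier coefficients of $g\mathbf 1_{[0,T]}$ on $[0,2\pi]$.
\end{lem}
\begin{proof}
If $a$ has bounded variation and $G=\int_0^tg$, then $\int_0^tag=aG-\int_0^tG\,\mathrm da$. This gives the product bound. The others follow from $\|\int_0^te^{in\tau}\mathrm d\tau\|_{\cA}\lesssim\jb{n}^{-1}$, with Cauchy--Schwarz for the tail of the Fourier series.
\end{proof}

We need two norms on sequences. The unit ball of $\cZ$ is the convex hull of the sets $\{|a_k|\le\jb{k-\zeta}^{-1}\}$, $\zeta\in\mathbb Z^3$. The norm $\|a\|_{\pl}$ is the supremum of the $\ell^2$ norms of $a$ on the planes $\{k\cdot\xi=n\}$, $0<|\xi|\lesssim N$. For frequencies $O(N)$,
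\begin{equation}\label{Z}
\|a\|_{\pl}+\|a\|_{H^{-1/2}}\prec\|a\|_{\cZ}.
\end{equation}

A \emph{mode operator} of frequency $\xi\ne0$ is a self-adjoint $E$ with $\|E\|\lesssim1$ whose matrix is supported on $k-k'=\pm\xi$. Each time frequency of $e^{-it\Delta}Ee^{it\Delta}$ involves two planes, and distinct frequencies involve distinct planes for each sign. Hence Plancherel's theorem and Lemma \ref{spaces} give
\begin{equation}\label{kato}
\|(Ea,y)\|_{L^2_t}\lesssim\|a\|_{\cA\pl}\|y\|_{\cA},\qquad \|fEa\|_{\cS}\prec\|f\|_{L^2_t}\|a\|_{\cA\pl}.
\end{equation}

\section{Structure of the solution: trees}\label{structure}

\subsection{Trees and the a priori bounds}
The \emph{elementary operators} are multiplication by $e^{i\xi\cdot x}$ with $|\xi|\lesssim N$, and the multipliers
\[
e^{i\alpha},\quad e^{ik\cdot x},\quad e^{it|k|^2},\quad S,\quad \Pi_K,\quad L^{-3}C_L,\quad L^{-3}\partial_sC_L .
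\]
A \emph{vertex} is a trilinear map
\[
(a,a',a'')\mapsto\Big(L^b\sum\hV_L(k_1-k_2)\,a_{k_1}\overline{a'_{k_2}}a''_{k_3}\Big)_k,
\]
summed over $k_1-k_2+k_3=k$, $k_2\notin\{k_1,k_3\}$ and $|k_1|^2-|k_2|^2+|k_3|^2-|k|^2=\Omega$, for fixed $L$ and $\Omega$.

A \emph{tree} is a polynomial map $u\mapsto T(u)$ obtained by composing a bounded number of elementary operators and vertices. All constants may depend on this number. The \emph{shift} $\zeta$ of a tree is the signed sum of its vectors $\xi$. A \emph{scalar tree} is a function $(T(u),T'(u))$. The transposes of a vertex are vertices. So the gradient of a scalar tree is a finite sum of trees, and the bracket of two scalar trees is a finite sum of scalar trees.

We write $\cT$ for the span of the trees, or of the scalar trees, of size at most some $n$. Its unit ball is their absolutely convex hull, and $n$ may grow from one line to the next. Substitution, gradient and bracket are bounded operations on these spaces. By Lemma \ref{spaces}, $\|Q_L(t,\cdot)\|_{\cS\cT}\prec L^{-b}$.

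\begin{prop}\label{static}
Let $u$ have law $\mu^s$. The following hold uniformly in $s$, for deterministic trees and operators.
\begin{enumerate}
\item For a tree $T$ we have $\|T(u)\|_{\cZ}\prec1$. If trees evaluated at $u$ are placed in two slots of a vertex, the resulting operator has norm $\prec1$.
\item If $F$ is a scalar tree and $E$ is a self-adjoint contraction of bandwidth $B$, then $|(\nabla F(u),iEu)|\prec B^C$.
\item Let $\cO$ be a finite family of self-adjoint contractions of bandwidth $B$ that involve only frequencies $\jb{k}\ge M$. Then
\[
\max_{O\in\cO}\big|(Ou,u)-\operatorname{tr}(\jb{\nabla}^{-2}O)\big|\prec(B+\log\#\cO)M^{-c}.
\]
\item Let $\cO$ be a finite family of contractions and $T$ a tree. If the bandwidths, $\log\#\cO$ and the shift of $T$ are at most $M^{1/2}$, then $\max_{O\in\cO}\|\Pi_M^\perp OT(u)\|_{\pl}\prec1$.
\item We have $\|\nabla\cW\|_{H^{-2}}\prec1$, $\|\cY\|\prec N^{-1/2-c}$ and $|\mathfrak r-\E\mathfrak r|\prec N^{-c}$.
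\end{enumerate}
\end{prop}

In particular, (3) gives $|\rho_e|\prec|\xi|$ and $|r(x)|+|\partial_sr(x)|+|\cM|\prec1$.

Since $\mu^s$ is invariant, these bounds hold at $v(t)$ simultaneously for all $t\in[0,1]$. Indeed, $\|u\|\le N$ is conserved, so a net of $N^{O(1)}$ times suffices. Our conclusions will use only finitely many exponents $\varepsilon$ and tree sizes, and $N^{O(1)}$ deterministic families $\cO$. We call a trajectory \emph{good} if it satisfies all these instances of Proposition \ref{static} at all times. A trajectory with $\mu^s$-distributed datum fails to be good with probability $O(N^{-D})$, for every $D$.

\subsection{The decomposition}

\begin{prop}\label{picard}
Let $v$ be good and $\varepsilon>0$. Divide $[0,1]$ into intervals $[t_j,t_{j+1}]$ of length about $N^{-5\varepsilon}$. On each of them, up to an error negligible in $\cA$,
\[
v(t)=T_j(t)(v(t_j)),\qquad \|T_j\|_{\cA\cT}\lesssim1,
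\]
where the trees have shift $O(N^\varepsilon)$. Consequently
\begin{equation}\label{eval}
\|T(t)(v(t))\|_{\cA\cZ}\prec\|T\|_{\cA\cT},\qquad \|T(t)(v(t))\|_{\cS\cZ}\prec\|T\|_{\cS\cT}.
\end{equation}
The same holds for the operator norms in Proposition \ref{static} (1).
\end{prop}
\begin{proof}
Put $L_*=N^\varepsilon$ and write \eqref{profile} as
\[
i\dot v=\sum_{L>L_*}\nabla Q_L(t,v)+\Big[\sum_{L\le L_*}(\varphi_L-C_L)+\sum_{L>L_*}f_L\Big]v .
\]
Regard the coefficients $\rho_e(t)$ and $r(t,x)$ in the bracket as given functions. The bracket is then a linear element of $L^\infty_t\cT$ of norm $\prec L_*^4$. On $[t_j,t_{j+1}]$ the right hand side therefore has $\cS\cT$ norm $\prec L_*^{-b}$.

By Lemma \ref{spaces}, the Picard iterates converge geometrically in $\cA\cT$ with ratio $L_*^{-b/2}$. A bounded number of iterations gives $T_j$ with a residual that is negligible when evaluated at $v(t_j)$. The difference $d=v-T_j(v(t_j))$ solves an equation whose linear part has $\cS$ norm $o(1)$, by Proposition \ref{static} (1). Its nonlinear part is $O(N^{C}\|d\|^2)$. By continuity $d$ is negligible.

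Finally, substituting $T_j$ into a tree gives an element of $\cA\cT$. Sum over the intervals and recall that $\varepsilon$ is arbitrary.
\end{proof}

Let $\cF_L^M$ be $\cF_L$ with each $E_e$ replaced by $\Pi_ME_e\Pi_M$.

\begin{lem}\label{basic}
Let $v$ be good and $M\ge L^{10}$. Then
\[
\|\cL_{0,L}\|_{\cS}+\|\Pi_M^\perp\varphi_L\Pi_M^\perp\|_{\cS}+\|\cF_L-\cF_L^M\|_{\cS}\prec L^{-b}.
\]
Let $M\ge L_*^{10}$, and let $\cP(t)$ be self-adjoint and within distance $1$ of $\Pi_M^\perp\sum_{L\le L_*}\varphi_L\Pi_M^\perp$. Then the unitary solution of $i\dot{\cU}=\cP\cU$, $\cU(0)=1$, satisfies $\|\cU\|_{\cA}+\|\dot{\cU}\|_{\cS}\prec1$.
\end{lem}
\begin{proof}
The nonresonant parts are vertices with two slots filled, so Proposition \ref{picard} applies. The multiplier $f_L$ is $\prec L^{-b}$. The remaining resonant parts have kernels $O(|\hV_L(k-j)v_kv_j|)$ with $\jb{k}\gtrsim L^4$, hence norms $\prec L^{-5}$.

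For the second claim, the terms with $L\le N^\varepsilon$ have norm $\prec N^{4\varepsilon}$ and the others have $\cS$ norm $\prec N^{-b\varepsilon}$. A Neumann series bounds the propagator in $\cA$ on intervals of length $N^{-5\varepsilon}$. By unitarity these bounds add up to $O(N^{5\varepsilon})$.
\end{proof}

\section{Large deviation and counting estimates}\label{prob}

This section proves Proposition \ref{static}. Let $W=(g_k/\jb{k})$ be the Gaussian free field on $\cV_{2N}$. For functions of Gaussian variables, $\prec$ refers here to all moments. Besides hypercontractivity and the Gaussian Poincar\'e inequality, we use three standard facts. The functions take values in finite-dimensional normed spaces, and $1\le p<\infty$.
\begin{itemize}
\item[(G1)] If $G'$ is an independent copy of a centered Gaussian vector $G$, then $\|F(G)-\E F\|_{L^p}\le\frac\pi2\|DF(G)G'\|_{L^p}$ \cite[Theorem 2.2]{Pi}.
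\item[(G2)] If $G$ is centered Gaussian with covariance at most $\lambda^2$ times that of $g$, then $\||G|\|_{L^p}\le\lambda\||g|\|_{L^p}$ for every seminorm $|\cdot|$. This is Jensen's inequality.
\item[(G3)] Let $g,g'$ be independent standard Gaussian vectors, and let all indices take $N^{O(1)}$ values. The matrix $\sum_{i,j}A_{kk'ij}g_ig'_j$ has norm $\prec$ the largest of the norms of $A$ as a map $k'\to kij$, $k'ij\to k$, $k'i\to kj$, $k'j\to ki$ \cite[Theorem 2.4]{BLNH}. We call these the four flattenings.
\end{itemize}

\subsection{A counting estimate}

\begin{lem}\label{count}
Suppose that $\xi$, $\eta$ and $\xi+\eta$ are confined to three balls in $\mathbb Z^3$ with centers $O(N)$ and radii $O(M)$, one of the radii being $K\geq 1$. Then the number of solutions of $\xi\cdot\eta=n$ with $\xi,\eta\ne0$ is $\prec K^2M^2$.
\end{lem}
\begin{proof}
Suppose first that $\xi$ lies in the ball of radius $K$; the case of $\eta$ is symmetric. If $\xi_1\eta_1\ne0$, fix the other four coordinates and use the divisor bound. The other two coordinates are treated alike. If all $\xi_i\eta_i$ vanish, then some $\eta_i$ vanishes, and there are $O(KM^2)$ solutions.

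If $\xi+\eta$ lies in the ball of radius $K$, fix it and fix $\xi_3$. Then $(\xi_1,\xi_2)$ lies on a circle, and the divisor bound in $\mathbb Z[i]$ gives $\prec K^3M$ solutions.
\end{proof}

\subsection{From the free field to the Gibbs measure}
Order the modes by increasing $|k|$, breaking ties arbitrarily. Define
\[
Y_k=S_k\jb{k}^{-2}\,\E\big[\cN_k(W)\mid W_j,\ j\text{ earlier than }k\big],\qquad X=W-Y .
\]
Thus $Y_k$ consists of the Wick monomials of $\cN_k$ that involve only earlier modes. Let $\mathsf H=D\cN(W)$, a matrix in the second Wiener chaos.

\begin{lem}\label{gauss}
We have $\|\Delta_KW\|_{L^\infty}\prec K^{1/2}$, $\|\Delta_KY\|_{L^\infty}\prec K^{-1/2}$, and
\begin{equation}\label{H}
\|\Delta_K\mathsf H\Delta_{K'}\|\prec\max(K,K'),\qquad \|\Delta_KDY\|\prec K^{-1}.
\end{equation}
Let $z$ be $\Delta_KY$, or let $z=\cY(W)$ and $K=N$. Then
\begin{equation}\label{He}
\|z\|\prec K^{-1/2-c},\qquad \|\Pi_{8K}\mathsf Hz\|_{H^{-1/2}}+\|\Pi_{8K}\mathsf H^*z\|_{H^{-1/2}}\prec K^{-c}.
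\end{equation}
\end{lem}
\begin{proof}
We use the sums
\[
\sum_{k_1\pm k_2=k}\jb{k_1}^{-2}\jb{k_2}^{-2}\lesssim\jb{k}^{-1},\qquad \sum_{k_1-k_2+k_3=k}\prod_i\jb{k_i}^{-2}\prec1,
\]
and the bound $O(K)$ for the sum of $\jb{k}^{-2}$ over any ball of radius $K$. They give the $L^\infty$ bounds. For \eqref{H}, decouple by (G1) and use (G3). The same sums bound all four flattenings of $\Delta_K\mathsf H\Delta_{K'}$ by $O(\max(K,K'))$. Only boundedness of the coefficients is used, so this also covers $DY$.

For \eqref{He}, split $z$ according to the size of the argument $\xi$ of $\hV$. The part with $|\xi|\le K^{1/10}$ has norm $\prec K^{1/10-3/2}$, and \eqref{H} handles it. The other part has coefficients $O(K^{-b/10})$. So it suffices to prove \eqref{He} with $c=0$ for arbitrary bounded coefficients.

Then $\E|z_k|^2\prec K^{-4}$, and all inputs of $z$ have frequency $O(K)$. Expand $(\mathsf Hz)_k$, for $|k|\lesssim K$, by the number of contractions between $\mathsf H$ and $z$.
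\begin{itemize}
\item With no contraction, the variance is $\prec K^{-4}\sum_{|j|\lesssim K}\jb{k-j}^{-1}\lesssim K^{-2}$.
\item One contraction gives a cubic Wick polynomial with coefficients $O(K^{-1})$, so again the variance is $\prec K^{-2}$.
\item Two contractions give a bounded multiple of $W_k$.
\end{itemize}
Each term is $\prec1$ in $H^{-1/2}$. The argument for $\mathsf H^*$ is the same.
\end{proof}

\begin{lem}\label{entropy}
Let $\mu^s(A)\ge e^{-p}$ and $\varepsilon>0$. There is a random $h$, defined jointly with $W$, such that $X+h\in A$ almost surely and $\E\|h\|_{H^1}^2\lesssim_\varepsilon N^\varepsilon+p$.
\end{lem}
\begin{proof}
Let $\gamma$ be the law of $W$, let $P=\cW+\cM^2/2$, and let $\nu=\mu^s(\,\cdot\mid A)$. The law of $X$ has entropy $\E\|Y\|_{H^1}^2$ relative to $\gamma$. By the Gibbs variational principle,
\[
\E_\nu P+\operatorname{Ent}(\nu|\gamma)\le p-\log\E e^{-P(W)}\le p+\E P(X)+\E\|Y\|_{H^1}^2 .
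\]
Couple $\gamma$ and $\nu$ one mode at a time, using optimal maps between the conditional laws. Talagrand's inequality $W_2^2(\nu',\gamma')\le2\operatorname{Ent}(\nu'|\gamma')$ for a standard Gaussian $\gamma'$ \cite{Ta}, together with the chain rule for entropy, gives a shift $z$ with $W+z\sim\nu$ and $\E\|z\|_{H^1}^2\le\operatorname{Ent}(\nu|\gamma)$. Each $z_k$ depends only on $W_k$ and earlier modes. With $h=z+Y$ we get
\begin{equation}\label{free}
\E\Big[P(X+h)-P(X)-2(\jb{\nabla}^2Y,h)+\|h\|_{H^1}^2\Big]\le p .
\end{equation}

We expand in $h$. Put $w=Sh$ and
\[
J=1+\|h\|_{H^1}^2+\|h\|^4+\||w|^2\|_{H^{-\beta/2}}^2 .
\]
Then $\|h\|_{H^r}\le J^{(1+r)/4}$ for $0\le r\le1$, and $\||w|^2\|_{H^{1/2}}\lesssim J$. The quartic terms and $\|h\|_{H^1}^2$ together are at least $cJ-C$. We claim that the other terms contribute at most $\E[\Xi J^{39/40}]$, where $\Xi\prec1$ depends only on $W$. Young's inequality then proves the lemma. The terms coming from $C_0$ and $\cM$ are $\prec J^{7/8}$, since $\|X\|_{H^{-1/2}}+|\cM(X)|\prec1$.

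\emph{Linear terms.} Since $h$ is adapted, in $\E(S\cN(W),h)$ we may condition $\cN_k$ on the modes up to and including $k$. This cancels $\jb{\nabla}^2Y$, except for the monomials containing the mode $k$. Those have variance $O(\jb{k}^{-2})$ and so are bounded in $H^{-1}$.

Next, $\cN(X)-\cN(W)$ is $\prec1$ in $H^{-1}$. For $\mathsf HY$ this follows from \eqref{H} and \eqref{He}. The other terms are averages against $V$ of products of translates, of type $WY^2$ or $Y^3$. They are $\prec1$ in $B^{-1/2}_{\infty,\infty}$.

\emph{Quadratic terms.} By \eqref{H}, and by the bound for $WY$ and $Y^2$ in $B^{-1/2}_{\infty,\infty}$, these are $\prec\|h\|_{H^1}\|h\|\le J^{3/4}$.

\emph{Cubic terms.} Let $F=(V-1)*|w|^2$. Since $SX$ is $\prec1$ in $B^{-1/2}_{\infty,\infty}$, the product rule gives
\[
\Big|\int Fw\,\overline{SX}\Big|\prec\|F\|\,\|w\|_{H^{1/2}}+\|F\|_{B^{1/2}_{q,\infty}}\|w\|_{L^{q'}} .
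\]
The first term is $O(J^{7/8})$. If $\beta\ge2/5$, take $q=2$. Interpolation gives $\|F\|_{H^{1/2}}\lesssim J^{5/7}$, so the second term is $O(J^{27/28})$. If $\beta<2/5$, take $q=4/3$. The second term is then
\[
\lesssim\|w\|_{H^{1/2-\beta}}\||w|^2\|\lesssim J^{3/8-\beta/4}J^{1/2+\beta/2}\le J^{39/40}. \qedhere
\]
\end{proof}

We draw three consequences.

First, $\mu^s(\|u\|\ge N+C\sqrt p)\le e^{-p}$ for large $N$, so polynomials in $u$ have polynomially bounded moments.

Second, suppose a bound holds at $X+h$ for all $\|h\|_{H^1}\le N^\varepsilon$, for a set of $W$ of probability $3/4$. Then it holds for $\mu^s$ outside an event of probability $e^{-N^\varepsilon}$. Indeed, otherwise apply the lemma to the set where it fails.

Third, let $W'$ be an independent copy of $W$, and let $F$ be a polynomial of bounded degree with values in a normed space. Then
\begin{equation}\label{transfer}
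\|F(X+aW')\|\prec1\ \text{ for }1\le a\le2\quad\Longrightarrow\quad\|F(u)\|\prec1\ \text{ under }\mu^s .
\end{equation}
To see this, fix $W$. For $\|h\|_{H^1}\le1$, the Cameron--Martin formula bounds $\E_{W'}F(X+h+aW')$ by $C\|F(X+aW')\|_{L^2(W')}$. This expectation is a polynomial of bounded degree in $a$ and in a dilation factor of $h$. Lagrange interpolation extends the bound to $a=0$ and $\|h\|_{H^1}\le N^\varepsilon$, with a loss $N^{O(\varepsilon)}$. Now use the second consequence.

\subsection{Proof of Proposition \ref{static}}
Let $U=X+aW'$. By \eqref{transfer} it suffices to prove (1), (2) and (4) with $U$ in place of $u$.

\emph{Proof of (1) and (4).} Let $y=T(U)$, where $T$ has shift $\zeta$. It is an odd polynomial in $(W,W')$, of some degree $d$, and every monomial of $y_k$ has total momentum $k-\zeta$. We show by induction on $T$ that
\begin{equation}\label{lip}
\|Dy\|\prec1,
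\end{equation}
where $Dy$ is the derivative in $(W,W')$, measured in $L^2$ operator norm. This holds for $U$ by \eqref{H}, and elementary operators preserve it.

The key point is the following. If all monomials of a polynomial of degree $d$ have momentum of length $\gtrsim K$, then its conditional expectation given the modes $|k|\ll K/d$ vanishes. The remaining modes have variance $O(K^{-2})$. Apply (G1) in these modes, and then (G2). For the part $y^K$ of $y$ with $\jb{k-\zeta}\sim K$ and any seminorm, we get
\begin{equation}\label{dom}
\big\||y^K|\big\|_{L^p}\lesssim K^{-1}\big\|\|Dy\|\big\|_{L^p}\,\big\||g^K|\big\|_{L^p},
\end{equation}
where $g^K$ is a standard Gaussian vector on the same frequencies. For $k=\zeta$ we use that $y$ is odd.

So \eqref{lip} implies $|y_k|\prec\jb{k-\zeta}^{-1}$. It also implies (4). There only $K\gtrsim M$ contributes, and $Og^K$ has $O(K^2)$ coordinates on a plane. By Gaussian concentration, $\max_O\|Og^K\|_{\pl}\prec K+(\log\#\cO)^{1/2}\lesssim K$.

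Now place $y_1,y_2$, both satisfying \eqref{lip}, in two slots of a vertex. Call their frequencies $k_1,k_2$, and those of the resulting matrix $k',k$. Decompose according to
\[
\jb{k_1-\zeta_1}\sim K_1,\qquad\jb{k_2-\zeta_2}\sim K_2,\qquad\jb{(k_1-\zeta_1)\pm(k_2-\zeta_2)}\sim K_0,
\]
where the sign is the relative sign of the two slots. The zero vector forms a separate piece $K_0=1$. The two largest of $K_0,K_1,K_2$ are comparable; call their size $M$, and call the smallest $K$. Let $Q(y_1,y_2)$ be the resulting piece of the matrix.

Apply the argument for \eqref{dom} to $Q$, whose monomials have momentum of size $K_0$. The derivative falls on one factor, and (G2) replaces that factor by a standard Gaussian. Use H\"older's inequality, and apply \eqref{dom} to the other factor. This yields
\[
\|Q-\E Q\|\prec\frac{\E\|Q(g,g')\|}{K_0\min(K_1,K_2)}\lesssim\frac{\E\|Q(g,g')\|}{KM}.
\]
We bound the flattenings in (G3) by $\prec KM$.

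If $k$ or $k'$ is fixed, the other three frequencies differ from it by $\xi$, $\eta$ and $\xi+\eta$. Here $\xi,\eta\ne0$ and $\xi\cdot\eta$ is prescribed. Lemma \ref{count} gives $\prec K^2M^2$ choices, which bounds the first two flattenings.

If $(k',k_1)$ is fixed, then $k_2$ lies on a sphere or on a plane, because resonant pairings are excluded from a vertex. It also lies in a ball of radius $O(\min(K_0,K_2))$. So it has $O(\min(K_0,K_2)^2)$ values. The same holds with the roles reversed, and Schur's test gives $\min(K_0,K_1)\min(K_0,K_2)\lesssim KM$. The last flattening is the same.

Finally, $\E Q$ vanishes unless $K_0=1$. In that case it has at most one entry in each row and column. By Lemma \ref{count} that entry is $\prec M^2M^{-2}$.

Thus the matrix has norm $\prec1$. This is the second claim of (1). By the Leibniz rule it also gives \eqref{lip} for a vertex applied to three trees, which closes the induction.

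\emph{Proof of (2).} Let $E_1=\jb{\nabla}^{-1}E\jb{\nabla}$. The group $e^{i\tau E_1}$ preserves the law of $(W,W')$. Its generator $\mathcal D$ kills constants and has norm at most $d$ on polynomials of degree $d$. By (1) and \eqref{Z}, $\|\nabla F(U)\|_{H^{-1/2}}\prec1$. By \eqref{H}, the gradient of $F(U)$ in $(W,W')$ is therefore $\prec1$ in $H^{-1}$. The Poincar\'e inequality gives $|\mathcal D[F(U)]|\prec1$.

On the other hand $\mathcal D[F(U)]=2(\nabla F(U),\mathcal DU)$, and
\[
\mathcal DU-iEU=i(E_1-E)(W+aW')+iEY-DY(iE_1W).
\]
This is $\prec B^C$ in $H^{1/2}$. Indeed, $E_1-E$ gains one derivative at the cost $B^C$, and $\Delta_KY$ satisfies \eqref{H} and depends only on $\Pi_KW$.

\emph{Proof of (3).} We write $u=W+z$ with $z=h-Y$ and $\|h\|_{H^1}\le N^\varepsilon$. Then $\|\Delta_Kz\|\prec K^{-1/2-c}$ and $\|z\|_{L^6}\prec1$, up to powers of $N^\varepsilon$. The terms containing $z$ are $\prec BM^{-c}$. The variable $(OW,W)$ has variance $O(M^{-1})$ and exponential tails at that scale, which gives the maximum over $\cO$.

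\emph{Proof of (5).} With the same $z$, write $\cN(u)=\cN(W)+\mathsf Hz+\cN'$. The remainder $\cN'$ consists of terms of type $Wz^2$ and $z^3$, so $\|\cN'\|\prec N^{1/2}$ and $\|\cN'\|_{H^{-2}}\prec1$. Together with Lemma \ref{gauss}, this bounds $\nabla\cW$ in $H^{-2}$.

We claim that $\|\Delta_{2N}\mathsf Hz\|\prec N^{1-c}$. By \eqref{H} this holds for the part of $z$ above frequency $N^{1/2}$. It also holds for the terms $\hV_L$ with $L>N^{1/2}$, whose coefficients are small. In the remaining terms $z$ is multiplied by one factor $W$ of frequency $O(N^{1/2})$ and by one more factor $W$, which gives $\prec N^{3/4}$. The claim follows, and with it the bound for $\cY$.

We now compute $\mathfrak r$. Differentiating a Wick polynomial with respect to its covariance gives, up to a constant,
\[
\partial_s\sum_L\cW_L=2(\Delta_{2N}\cN,u)+\operatorname{div}\cY .
\]
The first term cancels the derivative of $\|u\|_{H^1}^2$ along $\cY$. The terms with $C_0$ are $\prec N^{-1}$, and $\cM(\cY,u)\prec N^{-c}$. Hence
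\[
\mathfrak r=\mathrm{const}-2s\|\Delta_{2N}\cN(u)\|_{H^{-1}}^2+O(N^{-c}).
\]
By the estimates above,
\[
\|\Delta_{2N}\cN(u)\|_{H^{-1}}^2=\|\Delta_{2N}\cN(W)\|_{H^{-1}}^2-2(\mathsf H^*\cY(W),z)+O(N^{-c}).
\]
The middle term is $\prec N^{-c}$ by \eqref{He}. The first term has gradient $-\mathsf H^*\cY(W)$, so by \eqref{He} and the Poincar\'e inequality it is within $N^{-c}$ of its mean. Thus $\mathfrak r$ is within $N^{-c}$ of a constant, outside a set of negligible probability. By the moment bound we may take this constant to be $\E\mathfrak r$. \qed

\section{Estimates for the linearized equation}\label{lin}

All trajectories in this section are good. Let $\cR:\cS\to\cA$ be the solution operator of $\dot y=\cL_0y+g$, $y(0)=0$. By \eqref{kato} and \eqref{eval}, for a mode operator $E$ the maps $B_E:\cA\to L^2_t$ and $B_E^\dagger:L^2_t\to\cS$ have norm $\prec1$. The mode operators we use are $E_e$, $\partial_sE_e$, $\Pi_ME_e\Pi_M$ and $E_e-\Pi_ME_e\Pi_M$.

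\subsection{The density feedback}
Given $L_*$ and $M$, put
\[
\cK=\sum_{L\le L_*}(\cF_L-\cF_L^M),\qquad\cL^\flat=\cL_0-\cK,
\]
and let $\cR^\flat$ be the solution operator of $\cL^\flat$. Identity \eqref{sympl} also holds for $\cL^\flat$.

\begin{lem}\label{density}
There is $C_1=C_1(\beta)$ with the following property. Let $\Lambda\ge\max(N^{\kappa/11},2L_*)$ and $M\ge\Lambda^{C_1}$. Let $E,E'$ be mode operators with frequencies at most $\Lambda$, where $E$ involves only $\jb{k}\ge M/2$. If $R$ is $\cR$ or $\cR^\flat$, then
\[
\|B_{E'}RB_E^\dagger\|+\|\Pi_\Lambda RB_E^\dagger\|+\|B_ERB_{E'}^\dagger\|+\|B_ER\Pi_\Lambda\|\prec(1+\|R\|)\Lambda^{-1}.
\]
\end{lem}
\begin{proof}
Let $\|f\|_{L^2_t}=1$. We construct $y$ with $y(0)=0$ such that, for $\cL'\in\{\cL_0,\cL^\flat\}$,
\begin{equation}\label{approx}
\|\dot y-\cL'y-B_E^\dagger f\|_{\cS}+\|B_{E'}y\|_{L^2_t}+\|\Pi_\Lambda y\|_{\cA}\prec\Lambda^{-1}.
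\end{equation}
This proves the first two bounds. The same construction with $y(T)=0$, combined with \eqref{sympl}, proves the other two. Put $L_1=\Lambda^{2/b}$, $L_2=L_1^{10/b}$ and $\Pi'=\Pi_{M^{1/2}}^\perp$. We take $C_1$ so large that $M$ exceeds every power of $L_2$ that occurs below.

\emph{Step 1: a finite family of propagators.} Consider $\rho_e(t)$ for $|\xi|\le2L_2$. By Proposition \ref{static} (3), the frequencies above a suitable power of $L_2$ contribute at most $L_2^{-11}$ to it. By (5), the rest is Lipschitz in time with constant $L_2^C$. So these functions can be approximated within $L_2^{-10}$ by step functions from a deterministic family with at most $\exp(L_2^C)$ members.

Let $\varphi'$ be $\sum_{L\le L_2}\varphi_L$ with these step functions as coefficients, and let $\cU$ be the propagator of $\cP=\Pi'\varphi'\Pi'$. Lemma \ref{basic} applies to it. Also $\cP$ has norm at most $L_2^5$ and bandwidth $2L_2$. By the Dyson series, $\cU$ has bandwidth $L_2^7$ up to a negligible error. We ignore such errors from now on. Define
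\[
y(t)=\cU(t)\int_0^t\cU(\tau)^*B_E^\dagger f(\tau)\,\mathrm d\tau .
\]
Then $\|y\|_{\cA}\prec1$, and $y$ lives at frequencies $\jb{k}\ge M/3$.

\emph{Step 2: the trajectory follows $\cU$ at high frequencies.} Let $w=\Pi'v(0)$. We claim that
\begin{equation}\label{follow}
\|\Pi_{M/4}^\perp(v-\cU w)\|_{\cA\pl}\prec L_2^{-b}.
\end{equation}
The source $(\partial_t+i\cP)\Pi'v$ has three parts. One is supported at frequencies $O(M^{1/2})$ and never reaches $M/4$. One comes from the multipliers $C_L$ with $L\le L_2$ and is $\prec L_2^3M^{-3/4}$ in $L^2$. The third consists of the terms with $L>L_2$ and the error in $\varphi'$. It is $\Pi'$ applied to an element of $\cS\cT$ of norm $\prec L_2^{-b}$, evaluated at $v(t)$. Proposition \ref{picard} rewrites it in terms of trees of shift $O(L_2)$ evaluated at the points $v(t_j)$.

Expanding $\dot{\cU}$ in a Fourier series, we have up to a negligible error
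\[
\cU(t)=1+\sum_{|n|\le N^{O(1)}}O_n\int_0^te^{in\tau}\mathrm d\tau,\qquad\|O_n\|\prec1 .
\]
The scalar coefficients have total $\cA$ norm $\prec1$. The operators $1$, $O_n$, $O_n^*$ and $O_nO_{n'}^*$ belong to a deterministic family with at most $\exp(L_2^C)$ members, and have bandwidth $O(L_2^7)$. So Proposition \ref{static} (4) and Duhamel's formula give \eqref{follow}.

\emph{Step 3: the cancellation.} Let $E'$ be any mode operator of frequency at most $2L_1$. By \eqref{follow} and \eqref{kato}, we may replace both occurrences of $v$ in $B_{E'}y$ by $\cU w$, at the cost $\prec L_2^{-b}$. Put $\widetilde E=\cU^*E\cU$ and $\widetilde E'=\cU^*\Pi'E'\Pi'\cU$. What remains is
\[
\int_0^tf(\tau)\big(-i[\widetilde E'(t),\widetilde E(\tau)]w,w\big)\,\mathrm d\tau .
\]
By Proposition \ref{static} (3), the quadratic form equals its mean up to $L_2^CM^{-c}$. The mean is
\[
-i\operatorname{tr}\big(\widetilde E'(t)\Gamma\big),\qquad\Gamma=[\widetilde E(\tau),\jb{\nabla}^{-2}].
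\]
The operator $\Gamma$ lives at frequencies $\gtrsim M$. Its part $\Gamma_K$ at frequency $K$ has operator norm $O(L_2^CK^{-3})$, hence Hilbert--Schmidt norm $O(L_2^CK^{-3/2})$. A plane contains $O(K^2)$ points of size $K$, so Plancherel's theorem gives
\[
\|\operatorname{tr}(E'(t)\Gamma_K)\|_{L^2_t}\lesssim K\|\Gamma_K\|_{\rm HS}.
\]
Conjugating $\Gamma_K$ by $\cU(t)$ costs at most its variation in time, which is $O(L_2^5)$. Summing over $K\gtrsim M$ gives $O(L_2^CM^{-1/2})$. Hence $\|B_{E'}y\|_{L^2_t}\prec L_2^{-b}=L_1^{-10}$.

\emph{Step 4: the residual.} Consider $(\cL'+i\cP)y$. By Lemma \ref{basic}, the terms with $L>L_1$ contribute $\prec L_1^{-b}$. For $L\le L_1$, the potentials cancel up to the error in $\varphi'$, the multipliers $C_L$ are $O(L_1^3M^{-2})$ on the support of $y$, and $Z_Ly=0$. By Step 3, the terms $\cF_L$ and $\cF_L^M$ contribute $\prec L_1^3L_1^{-10}$. This proves \eqref{approx}.
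\end{proof}

\subsection{The resonant feedback}

\begin{lem}\label{shear}
Let $g$ be a combination of scalar trees with $\|g\|_{\cS\cT}\le1$, and let $y=\cR(-i\nabla g(t,v(t)))$. Then
\[
\|\mathsf By\|_{L^\infty}\prec1+\|\cR\|,\qquad\|\Pi_Ky\|_{\cA}\prec K^{1/2}(1+\|\cR\|).
\]
\end{lem}

Note that $y$ itself may have norm $N^{1/2}$, so the trivial bound for $\mathsf By$ is $N$.

\begin{proof}
Let $L_\sharp=N^\varepsilon$. It suffices to prove the bounds with a loss $L_\sharp^C$, where $C$ is independent of $\varepsilon$.

\emph{Step 1: a frozen Hamiltonian.} Regard $f_L(t)$ and $\cP(t)=\sum_{L\le L_\sharp}(\varphi_L-C_L)$ as given. Then $v$ follows the Hamiltonian $h=h_1+h_2$, where
\[
h_1(t,u)=\sum_{L>L_\sharp}\big[Q_L(t,u)+(f_L(t)u,u)\big],\qquad h_2(t,u)=(\cP(t)u,u).
\]
We have $\|h_1\|_{\cS\cT}\prec L_\sharp^{-b}$. The linearized operator of $h$ is $\cL_h=-iD\nabla h$, and
\begin{equation}\label{diff}
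\cL_0-\cL_h=\sum_{L\le L_\sharp}(\cF_L-Z_L)+\sum_{L>L_\sharp}Z_L'.
\end{equation}

Give operators $O$ on $\cV_{2N}$ the norm $\|O\|_*$, defined as the largest of three norms: that of $O$ in $\cT$, and those of $O$ and $O^*$ as maps $\cZ\to L^2$. Products of two elementary operators span all matrices, so $\|\cdot\|_*$ is within a factor $N^C$ of the operator norm. The proof of \eqref{kato} and Lemma \ref{spaces} show that $\cP$ is $\prec L_\sharp^C$ in the corresponding space $\cS$.

Call an operator with $\|O\|_*\le1$ a \emph{mark}, and allow marks in trees. Two facts follow from Proposition \ref{static} (1).
\begin{itemize}
\item[(a)] A tree with at least one mark is $\prec1$ in $L^2$. Indeed, the output of the mark is $\prec1$ in $L^2$, and each later vertex acts boundedly on it.
\item[(b)] A scalar tree with at least two marks is $\prec1$. Indeed, write it as $(T,OT')$ with $O$ one of the marks, and apply (a) to both $T,OT'$ or to both $O^*T,T'$.
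\end{itemize}
By Proposition \ref{picard}, the same bounds hold in $\cA$ along the trajectory.

\emph{Step 2: an approximate solution that is a Hamiltonian vector field.} Let $F_{0,0}=\int_0^tg$. For the other $0\le p\le n$ and $q\in\{0,1\}$, define
\[
F_{p,q}=-\int_0^t\big(\{F_{p-1,q},h_1\}+\{F_{p,q-1},h_2\}\big),
\]
where terms with a negative index are zero. Their sum $F$ satisfies $\|F\|_{\cA\cT}\prec L_\sharp^C$ and
\[
\partial_tF+\{F,h\}=g+\mathrm{Res},\qquad\mathrm{Res}=\sum_q\{F_{n,q},h_1\}+\sum_p\{F_{p,1},h_2\}.
\]
For $n$ large in terms of $\varepsilon$, the first sum is $O(N^{-10})$ in $\cS\cT$. The second has $\cS$ norm $\prec L_\sharp^C$ in the space of scalar trees with two marks.

Put $y^a=-i\nabla F(t,v(t))$. The chain rule gives $\dot y^a=\cL_hy^a-i\nabla(g+\mathrm{Res})$. By \eqref{eval} and Proposition \ref{static} (2),
\begin{equation}\label{ya}
\|y^a\|_{\cA\cZ}+\sup_{t,\Theta}|B_\Theta y^a|+\sup_{t,\ |\xi|\le2L_\sharp}|B_{E_e}y^a|\prec L_\sharp^C .
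\end{equation}

The remainder is $y-y^a=\cR d$, where $d=(\cL_0-\cL_h)y^a+i\nabla\mathrm{Res}$. We claim that $\|d\|_{\cS}\prec L_\sharp^C$. For Res use (a). For $\cF_L$ use \eqref{ya} and \eqref{kato}. The operators $Z_L$ in \eqref{diff} involve only frequencies up to $L_\sharp^4$. Finally, for $z,z'$ in the unit ball of $\cZ$,
\begin{equation}\label{Zprime}
\|Z_L'z\|+|(Z_L'z,iz')|\prec L^{-1},
\end{equation}
because $\sum_{\jb{k}\gtrsim L^4}\jb{k}^{-2}\jb{k-\zeta}^{-2}\prec L^{-4}$. This proves the claim, and with it the bound for $\Pi_Ky$.

\emph{Step 3: duality.} It remains to bound $B_\Theta\cR d$ at a given time $t_1$. Repeat Step 2 backward from $t_1$, with no source and with terminal value $F'(t_1,u)=(\Theta u,u)$. This gives $y'=-i\nabla F'(t,v(t))$ such that $y'(t_1)=-i\Theta v(t_1)$, \eqref{ya} holds for $y'$, and $\|\dot y'-\cL_0y'\|_{\cS}\prec L_\sharp^C$. By \eqref{sympl},
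\[
|B_\Theta\cR d(t_1)|\prec L_\sharp^C\|\cR\|+\Big|\int_0^{t_1}(iy',d)\,\mathrm dt\Big| .
\]
The part of the integrand coming from Res is a multiple of $\{F',\mathrm{Res}\}$, which is bounded by (b). The part coming from $\cF_L$ is a sum of products $B_{E_e}y'\cdot B_{E_e}y^a$, which are bounded by \eqref{ya}. The parts from $Z_L$ and $Z_L'$ are bounded by their frequency support and by \eqref{Zprime}. So the integral is $\prec L_\sharp^C$.
\end{proof}

Let $\mathsf G=\mathsf B\cR\mathsf C$. Lemma \ref{shear}, applied to $g=\int f(t,\Theta)(\Theta u,u)\,\mathrm dm$, gives
\begin{equation}\label{G}
\|\mathsf Gf\|_{L^\infty}+K^{-1/2}\|\Pi_K\cR\mathsf Cf\|_{\cA}\prec(1+\|\cR\|)\|f\|_{L^1(\mathrm dt\,\mathrm d|m|)} .
\end{equation}
By \eqref{factor}, the solution operator of the full linearized equation is
\begin{equation}\label{full}
\cR+\cR\mathsf C(1-\mathsf G)^{-1}\mathsf B\cR .
\end{equation}
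We say that a trajectory is \emph{$\lambda$-stable} on $[0,T]$ if $\|\cR\|\le\lambda$ and $\|(1-\mathsf G)^{-1}\|_{L^\infty\to L^\infty}\le\lambda$.

\subsection{Stability is determined by the low modes}

\begin{prop}\label{stab}
There is $C_2=C_2(\beta)$ with the following property. Let $K$ be large, $\lambda\ge K^\kappa$ and $M=\lambda^{C_2}\le K/10$. Let $v,v'$ be good trajectories with cutoffs in $[K/2,K^{11}]$.
\begin{enumerate}
\item If $v$ is $\lambda$-stable and $\sup_{[0,T]}\|\Pi_M(v-v')\|\le M^{-1}$, then $v'$ is $\lambda^{11}$-stable.
\item If $T\le M^{-2}$, then $v'$ is $\lambda^{11}$-stable.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\ell=\lambda^{20/b}$. Choose $L_*$, $\Lambda$ and $M$ in turn, each a large power of the previous parameter. Primes refer to $v'$.

\emph{Step 1: removing and restoring $\cK$.} Write $E_e=E^l+E^h$ with $E^l=\Pi_ME_e\Pi_M$. Then $\cK$ is a combination of $O(L_*^3)$ terms $B_{E^h}^\dagger B_{E_e}$ and $B_{E^l}^\dagger B_{E^h}$. Let $R$ be $\cR$ or $\cR^\flat$, and suppose $1+\|R\|\le A\le\lambda^{10}$.

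In $(\cK R)^3$, expand all three factors $\cK$. The middle one has $B^\dagger_{E^h}$ on its left or $B_{E^h}$ on its right. So Lemma \ref{density} gives $\|(\cK R)^3\|\prec L_*^9A^3\Lambda^{-1}\ll1$. Also $\|\cK\|_{\cS}\prec1$ by Lemma \ref{basic}. Hence $1\pm\cK R$ has an inverse of norm $\prec A^2$. Therefore, if one of $\cR,\cR^\flat$ is bounded by $A$, the other is $\prec A^3$. By the resolvent identity and Lemma \ref{density}, in that case
\begin{equation}\label{low}
\|\Pi_\Lambda(\cR-\cR^\flat)\Pi_\Lambda\|\prec L_*^3A^4\Lambda^{-1}.
\end{equation}
In case (1), this shows $\|\cR^\flat\|\prec\lambda^3$.

\emph{Step 2: comparing $v$ and $v'$.} Let $\chi$ be a smooth multiplier equal to $1$ for $|k|\le2M$ and to $0$ for $|k|\ge3M$. Let $\cP'=\Pi_M^\perp\sum_{L\le L_*}\varphi_L'\Pi_M^\perp$. We claim that
\[
\|\chi\cL'^\flat-\cL^\flat\chi\|_{\cS}+\|(1-\chi)\cL'^\flat+i\cP'(1-\chi)\|_{\cS}\prec L_*^{-b}.
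\]
The terms with $L>L_*$ obey this by Lemma \ref{basic}. Let $L\le L_*$. The commutators of $\chi$ with the potentials are $\prec L_*^C/M$. We have $|\rho_e-\rho_e'|\prec L_*M^{-c}$, by the hypothesis and Proposition \ref{static} (3). The operators $\cF_L^M$ and $Z_L$ involve only frequencies up to $M$, and differ for $v$ and $v'$ by $\prec L_*^CM^{-1/2}$. The multipliers $C_L$ agree on the support of $\chi$, and are $O(L_*^3M^{-2})$ on that of $1-\chi$. This proves the claim.

Now let $y=\cR'^\flat g$. Estimate $\chi y$ with $\cR^\flat$, and $(1-\chi)y$ with the propagator of $\cP'$ from Lemma \ref{basic}. We obtain
\[
\|\cR'^\flat\|\prec\lambda^3,\qquad\|\Pi_\Lambda(\cR'^\flat-\cR^\flat)\Pi_\Lambda\|\prec\lambda^6L_*^{-b}.
\]
Step 1 for $v'$ gives $\|\cR'\|\prec\lambda^9$. With \eqref{low}, it also gives $\|\Pi_\Lambda(\cR'-\cR)\Pi_\Lambda\|\prec\lambda^6L_*^{-b}$.

\emph{Step 3: the operator $\mathsf G$.} Let $\mathbf 1_\ell$ restrict to the indices $\Theta$ with $L\le\ell$. By \eqref{G}, both $\mathsf G(1-\mathbf 1_\ell)$ and $\mathsf G'(1-\mathbf 1_\ell)$ are $\prec\lambda^9\ell^{-b}=\lambda^{-11}$. So $1-\mathsf G\mathbf 1_\ell$ has an inverse of norm at most $2\lambda$. It is block triangular, so the same is true of $1-\mathbf 1_\ell\mathsf G\mathbf 1_\ell$.

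This last block involves only frequencies up to $\ell^4$. By Step 2 it differs from the primed block by $\prec\ell^CL_*^{-b}\ll\lambda^{-1}$. Reversing these steps gives $\|(1-\mathsf G')^{-1}\|\prec\lambda^{10}$, which proves (1).

For (2), the terms of $\cL'^\flat$ with $L\le L_*$ have norm $\prec L_*^CM$. So $\|\cL'^\flat\|_{\cS}\ll1$ on $[0,T]$. Step 1 gives $\|\cR'\|\prec1$, and \eqref{G} gives $\|\mathsf G'\|\prec T$.
\end{proof}

\subsection{The response to a change of cutoff}

\begin{prop}\label{response}
If $c_0$ and then $\kappa$ are small enough, the following holds. Let $v$ be good and $N^{121\kappa}$-stable, and let
\[
\dot y=\cL y-i\nabla\partial_s\cW(t,v),\qquad y(0)=\cY(v(0)).
\]
Then $\sup_{[0,T]}\|\Pi_{N^{c_0}}y\|\le\frac12N^{-c_0}$ for large $N$.
\end{prop}
\begin{proof}
Let $A=N^{121\kappa}$, and let $y_0$ solve the same problem with $\cL_0$ in place of $\cL$. We claim that for some $c'=c'(\beta)>0$,
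\begin{equation}\label{y0}
\|\mathsf By_0\|_{L^1(\mathrm dt\,\mathrm d|m|)}+\|\Pi_{N^{c'}}y_0\|_{\cA}\prec AN^{-c'}.
\end{equation}
Given this, $\mathsf By=\mathsf By_0+(1-\mathsf G)^{-1}\mathsf G\mathsf By_0$ is $\prec A^3N^{-c'}$ in $L^1$. Since $y=y_0+\cR\mathsf C\mathsf By$, the proposition follows from \eqref{G}.

We treat the contributions to $y_0$ one at a time, with a small constant $a>0$. Recall that $|B_\Theta z|\prec N^{1/2}\|z\|$.

The initial datum contributes $\prec AN^{-1/2-c}$ in $\cA$, by Proposition \ref{static} (5). This is enough.

For $L>N^a$, freeze the coefficients $r$ and $\partial_sr$ in $\nabla\partial_sD_L$. Then these terms form a source as in Lemma \ref{shear}, of norm $\prec N^{-ab}$.

For $L\le N^a$ the source is
\[
\sum_e\hV_L(e)\big[B_{E_e}^\dagger(\partial_s\rho_e)+B_{\partial_sE_e}^\dagger\rho_e\big]+i(\partial_sC_L)v .
\]
The last term is $\prec N^{3a-3/2}$ in $L^2$. The operator $\partial_sE_e$ involves only frequencies above $N/2$, so $|\partial_s\rho_e|\prec N^{a-c}$. Hence Lemma \ref{shear} handles the first term.

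For the middle term, Lemma \ref{shear} gives $\|\mathsf By_0\|_{L^\infty}\prec AN^{Ca}$. So the indices $\Theta$ of scale above $\ell$ contribute $\prec AN^{Ca}\ell^{-b}$ to \eqref{y0}. The other indices involve only frequencies up to $\ell^4$. Lemma \ref{density} with $M=N$ bounds $\Pi_\Lambda y_0$ by $\prec AN^{Ca}\Lambda^{-1}$. Take $\ell$ a large power of $N^a$ and $\Lambda$ a large power of $\ell$. Then take $a$ so small that $\Lambda^{C_1}\le N$. This proves \eqref{y0}.
\end{proof}

\section{Global well-posedness and measure invariance}\label{global}

We take $c_0$ smaller than all the exponents $c$ that we use, and $\kappa$ so small that $11\kappa C_2\le c_0/10$.

\subsection{The Gibbs measure}
Fix a grid in $s\in[0,1]$ of mesh $N^{-D_0}$, with $D_0$ large. For $u\in\cV_{2N}$, solve $\partial_su_s=\cY(u_s)$ backward from $u_1=u$. Note that $\Pi_Nu_s=\Pi_Nu$. Let $\cE_N$ be the set of $u$ such that the path exists on $[0,1]$ and, at every grid point $s$, the trajectory $v^s$ with datum $u_s$ is good.

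\begin{lem}\label{meas}
We have $\mu_{2N}(\cV_{2N}\setminus\cE_N)\lesssim N^{-1}$ and $\|(\Pi_N)_*\mu_{2N}-\mu_N\|_{\rm TV}\lesssim N^{-c_0}$.
\end{lem}
\begin{proof}
Integration by parts gives $\E\mathfrak r=\E\,\partial_sH^s$ under $\mu^s$. So along the flow of $\cY$, the logarithm of the density of $\mu^s$ times the Jacobian has derivative $-(\mathfrak r-\E\mathfrak r)$.

Let $u\sim\mu^1$, and suppose the trajectories are good at the first $j$ grid points. By Proposition \ref{static} (5) and polynomial Lipschitz bounds, the path continues to the next grid point $s$, with $|\mathfrak r-\E\mathfrak r|\le N^{-c_0}$ along the way. On this event the law of $u_s$ is at most $(1+2N^{-c_0})\mu^s$. So the probability of a first failure at $s$ is negligible. Summing over the grid proves the first claim. It also shows that $(\Pi_N)_*\mu^1$ and $(\Pi_N)_*\mu^0$ differ by $O(N^{-c_0})$.

Finally, let $\mu'$ be the product of $\mu_N$ with the free field on the frequencies $N<\jb{k}\le2N$. The density of $\mu^0$ with respect to $\mu'$ is proportional to
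\[
\exp\big(-\tfrac12\cM^2+\tfrac12(\|\Pi_Nu\|^2-\sigma_N)^2\big).
\]
By Proposition \ref{static} (3), the exponent is $\prec N^{-c}$ under both measures. So they too differ by $O(N^{-c_0})$.
\end{proof}

Hence $(\Pi_N)_*\mu_{N'}$ converges in total variation as $N'\to\infty$. The limits are consistent and define a measure $\mu$ with $\|(\Pi_N)_*\mu-\mu_N\|_{\rm TV}\lesssim N^{-c_0}$. Proposition \ref{static} (1) and the Borel--Cantelli lemma give $|u_k|\lesssim\jb{k}^{-1+\varepsilon}$ almost surely. So $\mu$ is supported in $H^{-1/2-}$, which proves part (1) of Theorem \ref{main}.

\subsection{Convergence on a short interval}

\begin{prop}\label{conv}
Let $K$ be large, $K<N\le\infty$, and $K_j=K^{11^j}$. Let the initial datum $u$ satisfy $\Pi_{2N'}u\in\cE_{N'}$ for $K\le N'<N$. Suppose that some good trajectory $\bar v$ on $\cV_K$ with $s=1$ is $K^{11\kappa}$-stable on $[0,T]$, and that $\sup_{[0,T]}\|\Pi_{K^{c_0}}(v_K-\bar v)\|\le K^{-c_0}$. Then
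\begin{equation}\label{cauchy}
\sup_{[0,T]}\|\Pi_{N'^{c_0}}(v_{2N'}-v_{N'})\|\le N'^{-c_0}\qquad(K\le N'<N).
\end{equation}
Moreover $v_{K_j}$ is good and $K_j^{11\kappa}$-stable whenever $K<K_j\le N$.
\end{prop}
\begin{proof}
We move upward through the cutoffs $K\le N'<\min(N,K_1)$, and for each of them through the grid points $s$. As long as the bound in \eqref{cauchy} has held for the steps already taken, the current trajectory $v^s$ is within $O(K^{-c_0})$ of $\bar v$ on frequencies up to $K^{c_0}$. By Proposition \ref{stab} (1) with $\lambda=K^{11\kappa}$, it is $K^{121\kappa}$-stable.

So the operator \eqref{full} is bounded by $N'^C$. The derivatives of the vector field \eqref{profile} are also polynomially bounded. If $D_0$ is large, a continuity argument gives, at the next grid point $s'$,
\[
v^{s'}=v^s+(s'-s)y+O(N'^C|s'-s|^2),
\]
with $y$ as in Proposition \ref{response}. Summing over the grid gives \eqref{cauchy} for $N'$.

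At the cutoff $K_1$ we reach a good trajectory $v_{K_1}$ which is $K_1^{11\kappa}$-stable. Take it as the new $\bar v$ and repeat.
\end{proof}

Let $\mathcal G_K$ be the set of $u$ with $\Pi_{2N'}u\in\cE_{N'}$ for all $N'\ge K/2$, and put $T=K^{-c_0/4}$. By Lemma \ref{meas},
\[
\mu(\mathcal G_K^c)\lesssim K^{-c_0}=T^4 .
\]
For $u\in\mathcal G_K$, Proposition \ref{stab} (2) with $\lambda=K^\kappa$ shows that $v_K$ is $K^{11\kappa}$-stable on $[0,T]$. So Proposition \ref{conv} applies with $\bar v=v_K$ and $N=\infty$.

The phases $\|\Pi_Nu\|^2-\sigma_N$ converge almost surely at a polynomial rate, by Proposition \ref{static} (3). Hence, almost surely on $\mathcal G_K$, the solutions $u_N$ have a limit $\Phi_tu$ on $[0,T]$, and for some $a>0$
\begin{equation}\label{rate}
\sup_t\|\Pi_{N^a}(u_N(t)-\Phi_tu)\|=O(N^{-a}).
\end{equation}

\subsection{Restarting, and the end of the proof}
Let $\Phi^N_t$ be the flow of \eqref{trunc} on $\cV_N$.

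\begin{lem}\label{restart}
Let $\psi_N\in\cV_N$ and $\psi$ be random, with the law of $\psi_N$ within $O(N^{-c_0})$ of $\mu_N$ in total variation. Suppose that on an event $\Omega_0$ we have $\|\Pi_{N^a}(\psi_N-\psi)\|=O(N^{-a})$ for some $a>0$. Then the law of $\psi$ on $\Omega_0$ is at most $\mu$. Almost surely on $\Omega_0\cap\{\psi\in\mathcal G_K\}$, there is $a'>0$ such that
\[
\sup_{0\le t\le T}\|\Pi_{N^{a'}}(\Phi^N_t\psi_N-\Phi_t\psi)\|=O(N^{-a'}).
\]
\end{lem}
\begin{proof}
The first claim follows by passing to the limit in finite-dimensional marginals. For the second we may assume that $a$ is a fixed rational number. Let $K_j$ be the largest scale with $K_j^{D_1}\le N^a$, where $D_1$ is large.

The trajectory $\bar v$ on $\cV_{K_j}$ with datum $\Pi_{K_j}\psi$ is good and $K_j^{11\kappa}$-stable. By the polynomial bound for \eqref{full}, the trajectory with datum $\Pi_{K_j}\psi_N$ stays within $K_j^{-1}$ of it. The conditions $\Pi_{2N'}\psi_N\in\cE_{N'}$ for $K_j\le N'<N$ fail with total probability $O(K_j^{-c_0})$. This is summable over dyadic $N$, because $K_j\ge N^{a/(11D_1)}$.

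So Proposition \ref{conv} applies to $\psi_N$ for all large $N$. It shows that the profile of $\Phi^N_t\psi_N$ is within $O(K_j^{-c_0})$ of $\bar v$ on frequencies up to $K_j^{c_0}$. The limiting profile of $\psi$ is equally close to $\bar v$. The phases are compared in the same way, through the cutoff $K_j$, using Proposition \ref{static} (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2) and (3)]
Let $u_{\rm in}\sim\mu$. By the invariance of $\mu_N$, the law of $u_N(t)$ is within $O(N^{-c_0})$ of $\mu_N$ at every time. Fix $t_*>0$, and apply Lemma \ref{restart} at the times $0,T,2T,\dots$ up to $t_*$. We get \eqref{rate} on $[0,t_*]$ outside a set of probability $O((1+t_*/T)T^4)$. Letting $K\to\infty$, we get it almost surely. Negative times follow by complex conjugation.

By invariance, Proposition \ref{static} (1) and the Borel--Cantelli lemma, almost surely
\[
\sup_{|t|\le t_*}|(u_N(t))_k|\le N^{\varepsilon'}\jb{k}^{-1}
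\]
for every $\varepsilon'>0$ and all large $N$. Take $\varepsilon'\ll a\varepsilon$, and use this bound above the frequency $N^a$ and \eqref{rate} below it. Then $u_{2N}-u_N$ decays polynomially in $C([-t_*,t_*];H^{-1/2-\varepsilon})$. This proves (2).

The law of $\Phi_tu_{\rm in}$ is the limit of the laws of $u_N(t)$, so it is $\mu$. Finally, repeat the iteration of Lemma \ref{restart} starting from $\psi_N=u_N(t)$ and $\psi=\Phi_tu_{\rm in}$. It shows that $u_N(t+t')=\Phi^N_{t'}\psi_N$ converges to $\Phi_{t'}\psi$ almost surely. This is the group property.
\end{proof}

\end{document}
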